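\documentclass[11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage{a4wide}

\numberwithin{equation}{section}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prp}[Def]{Proposition}
\newtheorem{Remark}[Def]{Remark}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\der}{\mathrm{d}}
\newcommand{\eps}{\epsilon}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\oW}{\overline{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Hf}{H_{\mathrm{f}}}
\newcommand{\Eint}{E_{\mathrm{int}}}
\newcommand{\ELif}{E_{\mathrm{Lif}}}
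\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}

\title[The Lifshitz formula as a macroscopic limit]
{The Lifshitz formula and the photon field in inhomogeneous media as macroscopic limits of interacting quantum matter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The quantum theory of the photon field in a dielectric, and the Lifshitz formula for the Casimir interaction, treat matter as a linear continuum. In this article both are derived from a microscopic Hamiltonian that is not quadratic. It describes bodies of arbitrary shape made of two-level or anharmonic atoms. The atoms are arranged periodically or at random, at a fixed positive density, and are coupled through their dipole moments to the quantised Maxwell field. Under a stability condition on the single atom, the interaction energy of large bodies and the force between them are asymptotically given by the Lifshitz formula, with a dielectric function that depends only on the bulk material. The error estimate is uniform in the speed of light, and so covers the van der Waals regime, the retarded Casimir regime and the crossover between them. On the same scale the interacting Euclidean field becomes the free photon field of the inhomogeneous medium.
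\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The photon field in an inhomogeneous medium was quantised by Strohmaier in \cite{S}, with a view to treating Casimir interactions by spectral theory. Matter enters that construction only through boundary conditions and the coefficients of a linear wave equation. The same is true of the trace formulae that followed \cite{HSW,FS,SW,HoS}. The purpose of this paper is to derive this description of a dielectric, and the resulting forces, from the atoms of which it consists.

According to Lifshitz \cite{L}, the interaction of two bodies whose distance is large on the atomic scale is determined by their dielectric functions $\eps(\rmi\xi)$ at imaginary frequencies. For general shapes the prediction takes the form \cite{EGJK,KK}
\begin{equation}\label{TGTG}
 \ELif=\frac{1}{2\pi}\int_0^\infty \log\det\left(1-T_1G_{12}T_2G_{21}\right)\der\xi ,
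\end{equation}
where $T_i$ is the classical scattering operator of the $i$-th body and $G$ is the free Maxwell propagator. Measurements of Casimir forces are compared with this theory. It rests on the assumption that the fluctuations of field and matter are those of a linear system.

For a microscopic model this assumption is far from obvious. An atom does not respond linearly, and the fluctuating field it receives from its neighbours does not become small when the bodies become large. If the bodies have size and distance of order $R$, their ground state energy is of order $R^3$, with surface terms of order $R^2$. Neither can be computed. The interaction \eqref{TGTG} is only of order $\min(1,c/R)$, where $c$ is the speed of light. At fixed density, clusters of any number of atoms contribute at this order, and the dipole interaction between them is not absolutely summable.

I consider bodies $R\Omega_1,\ldots,R\Omega_N$ cut out of stationary ergodic configurations of atoms, which are coupled to the photon field by the electric dipole Hamiltonian \eqref{Ham}. There is no infrared cutoff, and neither the density nor the charge tends to zero. The main hypothesis is a bound on the susceptibility of one isolated atom (Definition \ref{stable}). Let $\Eint$ be the ground state energy of the whole system minus those of the separate bodies. The main result, Theorem \ref{main}, is that each material has a dielectric function for which
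$$
 \lim_{R\to\infty}\;\sup_{c\geq 1}\;\frac{\E\,|\Eint-\ELif|}{\min(1,c/R)}=0 .
$$
Here $\E$ is the average over the configurations, and it can be omitted for crystals. The same statement holds for the force. The dielectric function contains all many-body effects. It is given by a cell problem and also by a Kubo formula (Theorem \ref{kubo}). Theorem \ref{field} shows that the Euclidean field becomes Gaussian on the macroscopic scale. For fixed $c$ its limiting two-point function is given by the same spectral formula as that of the state constructed in \cite{S}.

The model has limitations. The nuclei are fixed, the electrons stay with their atoms, the temperature is zero, and magnetic polarisability is left out. Metals are not covered, and no rate of convergence is obtained.

The proof never computes the large terms in the energy. Switching on the coupling between the bodies expresses $\Eint$ through the two-point function of the polarisation, tested against a smooth kernel. A Langevin equation with one additional variable turns this two-point function into the averaged resolvent of a \emph{linear} Maxwell problem with random coefficients. That problem is then homogenised, one frequency at a time.

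Microscopic derivations of the Lifshitz formula in the physics literature go back to Renne \cite{R}, see also \cite{HoB}. Like the derivation of macroscopic quantum electrodynamics in \cite{HB}, they model atoms by harmonic oscillators, so that the theory is linear from the outset. For conductors at positive temperature, Buenzli and Martin \cite{BM} obtained the large distance force by resumming Mayer graphs. For a fixed number of atoms with Coulomb interaction, the van der Waals force is analysed in \cite{LT,AS}. Retardation for two atoms was studied by Miyao and Spohn \cite{MS1,MS2} under an assumption on higher cumulants, and by Miyao \cite{M} for harmonic atoms in the dipole approximation. Olivieri \cite{O} treats one atom and a wall in a dipole model with at most one photon. I know of no earlier proof of \eqref{TGTG} for a non-quadratic quantum model at positive density.

Several ideas are borrowed from statistical mechanics. That Gaussian scaling limits can be obtained by homogenising the covariance representation of Helffer and Sj\"ostrand \cite{HS} is due to Naddaf and Spencer \cite{NS}, see also \cite{GOS}. The comparison of states by coupled Langevin equations follows Funaki and Spohn \cite{FuS}, and the use of $L^p$-bounds for singular integrals to control higher cumulants follows Conlon and Spencer \cite{CS}. Convexity is gained by a Gaussian transformation, as in \cite{BB}. The Langevin equation is the preconditioned one of \cite{HSV}, and the cell problem is written in the manner of \cite{GP}.

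\subsection{The setting}
We fix non-empty bounded open sets $\Omega_1,\ldots,\Omega_N\subset\R^3$ with disjoint closures and boundaries of measure zero, and write $\Omega$ for their union. We also fix bounded open sets $O_i\supset\overline{\Omega_i}$ with disjoint closures. The bodies occupy the regions $R\Omega_i$, where $R$ is large. The atoms and the statistics of their arrangement depend neither on $R$ nor on $c$.

\subsection{Conventions}
Units are rationalised, with $\hbar=1$ and $c\geq1$. We write $L^2=L^2(\R^3;\C^3)$, with inner product linear in the first argument, and $\Pi$ for the projection onto divergence-free fields. The unitary dilation is denoted by $g_R(x)=R^{-3/2}g(x/R)$. The variable $t$ is imaginary time and $\xi$ is the dual frequency. Constants $C$ do not depend on $R$, $c$, $\xi$ or the interpolation parameter $s$.

\section{Macroscopic electrodynamics}

For $\kappa\in\R$ let $W(\kappa)$ be the Fourier multiplier on $L^2$ with symbol
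\begin{equation}\label{symbol}
 W(k,\kappa)=\frac{|k|^2-k\otimes k}{|k|^2+\kappa^2}.
\end{equation}
Then $0\leq W(\kappa)\leq1$ and $W(0)=\Pi$. With $W(\pm\infty)=0$ the family is strongly continuous on $[-\infty,\infty]$. The Maxwell propagator $G=1-W$ has integral kernel $(\kappa^2-\nabla\otimes\nabla)\,e^{-|\kappa||x|}/(4\pi|x|)$. For an operator $B$ and $s\in[0,1]$ we set
\begin{equation}\label{blocks}
 B^0=\sum_i 1_{O_i}B\,1_{O_i},\qquad B'=\sum_{i\neq j}1_{O_i}B\,1_{O_j},\qquad B^s=B^0+sB'.
\end{equation}
As a convex combination of $W^0$ and $W^1$, the operator $W^s$ satisfies $0\leq W^s\leq1$.

Let $\eps$ be equal to a real symmetric matrix $\eps_i\geq1$ on $\Omega_i$ and to $1$ outside $\Omega$. We define
$$
 \Xi(\eps,\kappa)=\log\det\left[\left(1+(\eps-1)G^0(\kappa)\right)^{-1}\left(1+(\eps-1)G^1(\kappa)\right)\right],
$$
where the operators act on $L^2(\Omega;\C^3)$. For $N=2$ this is the integrand in \eqref{TGTG}, with $G_{ij}=1_{\Omega_i}G1_{\Omega_j}$ and $T_i=(1+(\eps_i-1)G_{ii})^{-1}(\eps_i-1)$. We will also use
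$$
 \sa=1-\eps^{-1},\qquad M^s(\sa,\kappa)=\left(1-\sa W^s(\kappa)\right)^{-1}\sa,\qquad \Delta_\eps=\eps^{-1}\curl\curl .
$$
The operator $M^s$ makes sense whenever $\|\sa\|<1$. The operator $\Delta_\eps$ is $\tilde\delta_\Sigma\der_\Sigma$ in the notation of \cite{S}, with magnetic permeability one.

\begin{Prp}\label{macro}
The following hold.
\begin{itemize}
\item[(i)] There are vector fields $g_p$ with $|g_p|\leq1$, each vanishing outside one of the $O_i$, a summable family $\ell_{pp'}$, and $\delta>0$ such that
$$
 W'(\kappa)=\sum_{p,p'}\lambda_{pp'}(\kappa)\la\cdot,g_p\ra g_{p'},\qquad |\lambda_{pp'}(\kappa)|\leq \ell_{pp'}e^{-\delta|\kappa|}.
$$
Only pairs belonging to different bodies occur. In particular $W'(\kappa)$ is trace-class.
\item[(ii)] $\Xi(\eps,\kappa)=-\int_0^1\tr\left(W'(\kappa)M^s(\sa,\kappa)\right)\der s$.
\item[(iii)] $\Xi\leq0$, with strict inequality if $N\geq2$ and all $\eps_i>1$.
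\item[(iv)] $W+WM^1W=\eps\Delta_\eps(\Delta_\eps+\kappa^2)^{-1}$ for $\kappa\neq0$.
\end{itemize}
\end{Prp}

\begin{proof}
Near $\overline{O_i}\times\overline{O_j}$, $i\neq j$, every derivative of the kernel of $W(\kappa)$ is $O(e^{-\delta|\kappa|})$. Multiplying by a smooth cutoff and expanding in a Fourier series on a large box gives (i). On $L^2(\Omega;\C^3)$ we have $1+(\eps-1)G^s=\eps(1-\sa W^s)$, and (ii) follows by differentiating the determinant in $s$.

The operator $M^0$ is non-negative and block diagonal, and $\Xi=\log\det(1-B)$ for the self-adjoint operator $B=(M^0)^{1/2}W'(M^0)^{1/2}$. We have $\tr B=0$, and $B<1$ because $1-sB$ is invertible for all $s\in[0,1]$. Under the additional assumptions $B\neq0$. Now (iii) follows from $\log(1-b)<-b$ for $0\neq b<1$.

With $L=\curl\curl$ we have $W=L(L+\kappa^2)^{-1}$ and $1-\sa W=(\Delta_\eps+\kappa^2)(L+\kappa^2)^{-1}$. The left side of (iv) equals $W(1-\sa W)^{-1}=L(\Delta_\eps+\kappa^2)^{-1}$.
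\end{proof}

\section{Atoms and their coupling to the photon field}

\subsection{Atoms}
An atom will be described in its ground state representation by a triple $(h,q,\varphi)$. The Hamiltonian $h\geq0$ generates a symmetric Markov semigroup on the $L^2$-space of a standard probability space, with $h1=0$. The dipole variable $q$ is an $\R^n$-valued function on that space with all exponential moments. The form factor is a linear map $\varphi:\R^n\to C^\infty_0(\R^3;\R^3)$ which is isometric for the $L^2$-norm. The polarisation density of the atom is $\varphi q$, so the charge is absorbed in $q$.

Let $\mu$ be the law of the stationary process $q(t)$ generated by $h$. For a compactly supported external field $\psi\in L^2(\R;\R^n)$ put
$$
 U(\psi)=\log\int e^{\la q,\psi\ra}\der\mu,\qquad \der\mu_\psi=e^{\la q,\psi\ra-U(\psi)}\der\mu .
$$
Let $m(\psi)(t)$ be the mean of $q(t)$, and $X_\psi(t,t')$ the covariance matrix of $q(t)$ and $q(t')$, with respect to $\mu_\psi$. Thus $m$ is the gradient and $X$ is the Hessian of $U$.

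\begin{Def}\label{stable}
The atom is called \emph{stable} if
\begin{itemize}
\item[(S1)] $\mu$ is invariant under $q\mapsto-q$,
\item[(S2)] $\frac12|q|^2$ is form bounded by $h$ with relative bound less than one,
\item[(S3)] there is a function $j(t)=j_0e^{-\gamma|t|}$ with $\int_\R j<1$ such that the matrix norm of $X_\psi$ satisfies $|X_\psi(t,t')|\leq j(t-t')$ for all $\psi,t,t'$.
\end{itemize}
\end{Def}

We fix finitely many species of stable atoms. Let $\chi<1$ be the largest of the integrals $\int j$ and let $\gamma'$ be the smallest of the numbers $\gamma/4$. By Prop.~\ref{A1}, $m$ and $X$ extend to all fields with $\int e^{-\gamma'|t|}|\psi|<\infty$, and
\begin{gather}
 |m(\psi)-m(\psi')|\leq j*|\psi-\psi'|,\label{Lipm}\\
 |X_\psi(t,t')-X_{\psi'}(t,t')|\leq C\int e^{-\gamma'(|t-t'|+|t-t''|)}|\psi-\psi'|(t'')\,\der t''.\label{LipX}
\end{gather}

\subsection{Materials and the Hamiltonian}
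A \emph{material} is a random countable family of atoms $a$, each with a species, an orientation and a position $x_a\in\R^3$, whose law is stationary and ergodic under translations. We require the rotated and translated form factors $\varphi_a$ to have disjoint supports.

For each $i$ we fix a material. The $i$-th body is a random set $\Lambda_i$ of its atoms which agrees with $\{a\mid x_a\in R\Omega_i\}$ except within a fixed distance of $R\,\partial\Omega_i$. Nothing is assumed about the joint law of the materials. Deterministic crystals are included. Indeed, one may translate all bodies by one bounded random vector that is uniformly distributed modulo each of the lattices, and this does not change the energy.

The photon field lives on the Fock space over $\Pi L^2$. With $\omega=c|k|$, the field energy and the displacement field are
$$
 \Hf=\der\Gamma(\omega),\qquad D(g)=\tfrac{1}{\sqrt2}\left(a(\omega^{\frac12}\Pi g)+a^*(\omega^{\frac12}\Pi g)\right).
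$$
For a finite set $\Lambda$ of atoms we define
\begin{equation}\label{Ham}
 H_\Lambda=\sum_{a\in\Lambda}h_a+\Hf-D(P),\qquad P=\sum_{a\in\Lambda}\varphi_aq_a .
\end{equation}
Since $\pm D(P)\leq\theta\Hf+\frac{1}{2\theta}\sum_a|q_a|^2$ for $\theta>0$, condition (S2) shows that this form sum is self-adjoint and bounded below. Let $E(\Lambda)$ be the bottom of its spectrum. From now on $\Lambda=\Lambda_1\cup\ldots\cup\Lambda_N$, and the \emph{interaction energy} is
$$
 \Eint=E(\Lambda)-\sum_{i=1}^N E(\Lambda_i).
$$

\subsection{Examples and the relation to the Coulomb gauge}
Let $A(g)$ be the vector potential, defined like $D(g)$ with $\rmi\omega^{-1/2}$ in place of $\omega^{1/2}$. Conjugation by $e^{\rmi A(P)}$, the transformation of Power and Zienau \cite{PZ}, turns $\Hf$ into $\Hf-D(P)+\frac12\|\Pi P\|^2$. Because the supports are disjoint, the cross terms in $\frac12\|\Pi P\|^2$ cancel the Coulomb interactions $\la(1-\Pi)\varphi_aq_a,\varphi_bq_b\ra$. Thus \eqref{Ham} includes the electrostatic interaction of the atoms. The claims about stability below are proved in Prop.~\ref{A3}.

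\subsubsection{One-electron atoms}\label{exosc}
Let $\varrho\in C^\infty_0(\R^3)$ be radial with integral one, let $A_a$ be the vector potential averaged with $\varrho(\cdot-x_a)$, and let $z_a$ be the position of the electron relative to $x_a$. The Pauli--Fierz Hamiltonian in the dipole approximation is
$$
 \sum_a\left(\tfrac12(-\rmi\nabla_{z_a}-eA_a)^2+V(z_a)\right)+\Hf
 +\frac{e^2}{4\pi}\sum_{a<b}\frac{z_a\cdot z_b-3(z_a\cdot n_{ab})(z_b\cdot n_{ab})}{|x_a-x_b|^3},
$$
where $n_{ab}$ is the direction of $x_a-x_b$. Up to a constant per atom it is unitarily equivalent to \eqref{Ham} with
$$
 q=\lambda z,\qquad \lambda=e\|\varrho\|_{L^2},\qquad h=-\tfrac12\nabla^2+V+\tfrac13\lambda^2|z|^2-\mathrm{const}.
$$
Suppose that $V$ is smooth with bounded second derivatives. If $\nabla^2V\geq\omega_0^2>0$, the atom is stable for $\lambda^2<3\omega_0^2$. This has the form of the classical condition excluding the polarisation catastrophe, with $\|\varrho\|^2_{L^2}$ in the role of the density. More generally, $V$ may be the sum of a uniformly convex and a Lipschitz function, for instance a smeared Coulomb potential together with a confining term. Then the atom is stable for $|\lambda|$ below a threshold that depends only on $V$.

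\subsubsection{Two-level atoms}
Here $h=\frac{\omega_0}{2}(1-\sigma_x)$ and $q=\lambda\sigma_z$, and the atom is stable for $2\lambda^2<\omega_0$. If $\varphi$ is a smeared line segment, then \eqref{Ham} is unitarily equivalent to the Coulomb gauge Hamiltonian of electrons hopping between the ends of the segments with the usual Peierls phases. For such dimers no dipole approximation is involved.

\section{Correlation functions of the interacting system}

In this section $R$, $c$ and the configuration are fixed. We write $\iota$ for the isometry $(q_a)\mapsto\sum_a\varphi_aq_a$. The maps $m$ and $X$ act on families $\psi=(\psi_a)_{a\in\Lambda}$ atom by atom, and $U(\psi)=\sum_aU_a(\psi_a)$. Let $\bW$ be the operator on vector fields on $\R^3\times\R$ that acts at frequency $\xi$ as $W(\xi/c)$. Its kernel in time is $\frac12\omega e^{-\omega|t|}\Pi$. We form $\bW'$ and $\bW^s$ as in \eqref{blocks}, using the sets $RO_i$.

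\subsection{Path integrals}
For a bounded interval $I$ and a real $f\in L^2(\R^4;\R^3)$ let
$$
 Z_I(s,f)=\int\exp\left(\tfrac12\la\bW^s1_IP,1_IP\ra+\la1_IP,f\ra\right)\prod_{a\in\Lambda}\der\mu_a .
$$
In the representation in which $D$ acts by multiplication, $\Hf$ generates a Gaussian process $\mathcal{D}$ with covariance $\bW$. The Feynman--Kac--Nelson formula \cite{LHB} states that $e^{-|I|H_\Lambda}$ is obtained by inserting the weight $e^{\la\mathcal{D},1_IP\ra}$ into the path integral. Hence the semigroup preserves positivity and $\la e^{-|I|H_\Lambda}1,1\ra=Z_I(1,0)$. For unbounded $q$ these two facts follow by truncating $q$. By (S2) the truncated Hamiltonians converge in the strong resolvent sense, and the majorant $\exp(\frac12\sum_a\int_I|q_a|^2)$ is integrable.

Bounded functions are dense and each is dominated by a multiple of $1$. The growth rate of $Z_I(1,0)$ therefore determines $E(\Lambda)$. Since $Z_I(0,0)$ factorises over the bodies,
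\begin{equation}\label{FK}
 \Eint=-\lim_{I\uparrow\R}\frac{1}{|I|}\log\frac{Z_I(1,0)}{Z_I(0,0)} .
\end{equation}
The generating functional $\mathcal{Z}(f)$ of the Euclidean $n$-point functions of $D$ is defined as the limit, for $I\uparrow\R$, of the expectation of $e^{\la\mathcal{D},f\ra}$ in the normalised weighted measure. Integrating out $\mathcal{D}$ gives
\begin{equation}\label{genf}
 \mathcal{Z}(f)=e^{\frac12\la\bW f,f\ra}\lim_{I\uparrow\R}\frac{Z_I(1,\bW f)}{Z_I(1,0)} .
\end{equation}
The existence of the limit is part of Prop.~\ref{gauss}.

\subsection{A linear problem with random coefficients}
Let $w_0,\ldots,w_N$ be independent $\R^3$-valued white noises in $(x,t,\tau)\in\R^3\times\R\times\R$, independent of the bodies. We write $\E_w$ for the average over the noise alone and $\E$ for the full average. For $a\in\Lambda_i$ put
\begin{equation}\label{noise}
 \zeta_a=\sqrt2\int_{-\infty}^0e^{\tau}\varphi_a^*\bW^{\frac12}w^i(\tau)\,\der\tau,\qquad w^i=\sqrt s\,w_0+\sqrt{1-s}\,w_i .
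\end{equation}
Then $\zeta$ is a stationary Gaussian process in $t$ with covariance $\Gamma=\iota^*\bW^s\iota\leq1$. The kernel $\Gamma(t)$ is continuous and $O(t^{-4})$. Let $\Theta_\tau$ be the action on random variables of the shift in $\tau$, and let
$$
 K=\int_{-\infty}^0e^\tau\Theta_\tau\,\der\tau .
$$
Both $K$ and its adjoint are contractions on every $L^p(\PP)$, and they fix the variables that do not depend on the noise. For an interval $I$, possibly $I=\R$, consider the equation
\begin{equation}\label{fix}
 \psi=1_I\left(\zeta+\iota^*f+K\Gamma\,1_I\,m(\psi)\right).
\end{equation}
Given a solution, let $\cX=\iota\,1_IX_\psi1_I\,\iota^*$. By (S3) this operator on $L^2(\PP\times\R^4)$ satisfies $0\leq\cX\leq\chi$. On deterministic functions we define
\begin{equation}\label{Sdef}
 S_{I,f}=\E_w\,(1-\cX K\bW^s)^{-1}\cX .
\end{equation}

\begin{Prp}\label{rep}
Equation \eqref{fix} has a unique solution with $\E_w\int(1+|t|)^{-2}|\psi|^2\der t<\infty$. For bounded $I$, the operator $S_{I,f}$ is the Hessian of $\log Z_I(s,\cdot)$ at $f$, and
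$$
 \E_w\cX\leq S_{I,f}\leq\chi/(1-\chi).
$$
As $I\uparrow\R$ it converges strongly to $S_{\R,f}$.
\end{Prp}

\begin{proof}
Use the norm $\|\varpi\psi\|_{L^2(\PP\times\R)}$ with $\varpi(t)=(1+\beta|t|)^{-1}$, and note that $|\varpi(t)/\varpi(t')-1|\leq\beta|t-t'|$. In this norm $\Gamma$ is bounded by $1+\beta\int|t||\Gamma(t)|\der t$. By \eqref{Lipm}, $m$ has Lipschitz constant at most $\chi+C\beta$. For small $\beta>0$ the right sides of \eqref{fix} are therefore contractions, uniformly in $I$. They converge pointwise as $I\uparrow\R$, and hence so do their fixed points. By \eqref{LipX} the kernels $X_\psi(t,t')$ converge in probability. As they are dominated by $j$, the operators $\cX$ converge strongly, and the Neumann series gives the convergence of $S_{I,f}$.

Now let $I$ be bounded and work in the Hilbert space of families $\psi$ on $I$. There $\Gamma$ is trace-class, and $Z_I(s,f)=\E_w\,e^{U(\zeta+\iota^*f)}$. Let $\nu_f$ be the Gaussian measure with mean $\iota^*f$ and covariance $\Gamma$, weighted by $e^U$ and normalised. By \eqref{fix}, $\tau\mapsto\Theta_\tau\psi$ is a stationary solution of
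$$
 \der\psi=\left(-\psi+\iota^*f+\Gamma\nabla U(\psi)\right)\der\tau+\sqrt{2\Gamma}\,\der B_\tau .
$$
If $\Gamma$ has finite rank, this is a gradient diffusion whose unique invariant law is $\nu_f$. In general we truncate $\Gamma$ and $\zeta$ by finite rank spectral projections of $\Gamma$. The fixed points converge by the contraction property. The measures converge by dominated convergence, since $0\leq U(\psi)\leq\frac\chi2\|\psi\|^2$ and $\Gamma\leq1$. Hence $\psi$ has law $\nu_f$.

It follows that the gradient of $\log Z_I$ is $\iota1_I\E_w\,m(\psi)$. Differentiating the Gaussian integral once more shows that the Hessian is $\E_w\cX$ plus the covariance of $\iota1_Im(\psi)$, which gives the lower bound. On the other hand, \eqref{fix} can be differentiated with respect to $f$ in a direction $g$, by the contraction property and dominated convergence. The derivative $u$ of $\iota1_Im(\psi)$ satisfies $u=\cX(g+K\bW^su)$. This identifies the Hessian with \eqref{Sdef} and gives the upper bound.
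\end{proof}

\begin{Prp}\label{gauss}
The limit $F(f)=\lim_{I\uparrow\R}\log\left(Z_I(s,f)/Z_I(s,0)\right)$ exists, and
$$
 \left|F(f)-\tfrac12\la S_{\R,0}f,f\ra\right|\leq\sum_{l=1}^\infty\min\left(\chi^l\|f\|_{L^2}^2,\;C^l\|f\|_{L^2}\|f\|_{L^4}^2\right).
$$
\end{Prp}

\begin{proof}
By (S1) and Taylor's formula, the logarithm equals $\int_0^1(1-\theta)\la S_{I,\theta f}f,f\ra\der\theta$. This converges by Prop.~\ref{rep}. Let $\psi_\theta$ and $\cX_\theta$ belong to the source $\theta f$. The contraction property gives $\|\psi_\theta-\psi_0\|_{L^2}\leq\|f\|_{L^2}/(1-\chi)$. By \eqref{LipX} and H\"older's inequality on $\PP\times\R^4$,
$$
 |\la(\cX_\theta-\cX_0)u,u'\ra|\leq C\|f\|_{L^2}\|u\|_{L^4}\|u'\|_{L^4}.
$$
The operators $\cX_\theta$, $K$, $K^*$ and $\bW^s$ are bounded on $L^4$. For $\bW$ this is Mikhlin's multiplier theorem, and the bound does not depend on $c$, which can be removed by rescaling time. Expand $\la(S_{I,\theta f}-S_{I,0})f,f\ra$ in the Neumann series. The term with $l$ factors $\cX$ is at most $2\chi^l\|f\|^2_{L^2}$. Replacing one factor at a time shows that it is also at most $C^l\|f\|_{L^2}\|f\|^2_{L^4}$.
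\end{proof}

\subsection{A formula for the interaction energy}
From now on $I=\R$ and $f=0$ in \eqref{fix}, and $X_a=X_{\psi_a}$. By uniqueness, $\psi$ is stationary in $t$. Let $e^{\rmi t\eta}$ be the unitary group of time shifts on $L^2(\PP)$. We identify $u\in\cK=L^2(\PP;L^2)$ with the time-stationary field $e^{\rmi t\eta}u$.

The unitary map $u(t)\mapsto e^{-\rmi t\eta}u(t)$, followed by the Fourier transform in $t$, decomposes $\cX$ and $\bW^s$ into operators on $\cK$ depending on $\xi$. The fibre of $\cX$ is
\begin{equation}\label{Xxi}
 \cX_\xi u=\sum_a\varphi_a\int X_a(0,t)\,e^{\rmi t(\xi+\eta)}\varphi_a^*u\;\der t .
\end{equation}
It is self-adjoint and has norm at most $\chi$. The fibre $\bW^s_\xi$ is formed from the multiplier $W(k,(\xi+\eta)/c)$. Both are strongly continuous in $\xi$. Consequently $S_{\R,0}$ is a Fourier multiplier in time. In macroscopic coordinates its value at $\xi$ is the operator $S^s_R(\xi)$ on $L^2$ given by
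\begin{equation}\label{SR}
 \la S_R^s(\xi)g,g'\ra=\E_w\la(1-\cX_\xi K\bW^s_\xi)^{-1}\cX_\xi\,g_R,\,g'_R\ra .
\end{equation}
By Prop.~\ref{rep} this is the spectral density of the two-point function of the polarisation, so it is non-negative. It is real and even in $\xi$, because the path measure is invariant under time reversal.

\begin{Prp}\label{energy}
We have
$$
 \Eint=-\frac{1}{4\pi}\int_0^1\int_\R\tr\left(W'(R\xi/c)\,S^s_R(\xi)\right)\der\xi\,\der s .
$$
\end{Prp}

\begin{proof}
The kernel of $\bW$ is smooth for $x\neq x'$, and between the bodies it is $O((1+|t-t'|)^{-4})$ together with all its derivatives. Splitting the $t'$-axis into unit intervals, we see that $1_{[0,1]}\bW'$ is trace-class. Since $P$ has mean zero, we have for $I=[-T,T]$ and integer $T$
$$
 \partial_s\log Z_I(s,0)=\tfrac12\sum_{l=-T}^{T-1}\tr\left(1_{[l,l+1]}\bW'S_{I,0}\right).
$$
The terms are bounded uniformly in $l$, $T$ and $s$. By translation in time and Prop.~\ref{rep}, they converge as $T-|l|\to\infty$ to
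$$
 \tr\left(1_{[0,1]}\bW'S_{\R,0}1_{[0,1]}\right)=\frac1{2\pi}\int_\R\tr\left(W'(R\xi/c)S^s_R(\xi)\right)\der\xi .
$$
Now integrate over $s$ and use \eqref{FK}.
\end{proof}

\section{The infinite medium and its dielectric function}

Consider one material together with one independent white noise $w$. Define $\zeta_a$ for all its atoms by \eqref{noise}, with $w$ in place of $w^i$. Translations in space and time act on $\cS=L^2(\PP;\C^3)$ by a unitary group $e^{\rmi(x\cdot\sk+t\eta)}$, and we identify $u\in\cS$ with the stationary field $e^{\rmi(x\cdot\sk+t\eta)}u$. The material is ergodic and the noise is mixing under spatial translations. Hence the spectral projection of $\sk$ at zero is the expectation.

Let $\oW_\xi=W(\sk,(\xi+\eta)/c)$, where the symbol \eqref{symbol} is set to zero at $\sk=0$. This is a contraction on $\cS$, and it is strongly continuous in $(c,\xi)\in[1,\infty]\times\R$. Let $Q$ be the unit cube. Averaging over large cubes shows that stationary fields satisfy
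\begin{equation}\label{palm}
 \Big\|\sum_a\varphi_ap_a\Big\|_\cS^2=\E\sum_{x_a\in Q}|p_a|^2,\qquad \E\sum_{x_a\in Q}|\varphi_a^*v|^2\leq\|v\|_\cS^2 .
\end{equation}
The counterpart of \eqref{fix} for the infinite medium is the following equation for a real $\bar P\in\cS$:
\begin{equation}\label{bulk}
 \bar P=\sum_a\varphi_a\,m(\bar\psi_a),\qquad \bar\psi_a=\zeta_a+\varphi_a^*K\oW_0\bar P .
\end{equation}
Put $\bar X_a=X_{\bar\psi_a}$, and define $\bar\cX_\xi$ on $\cS$ by \eqref{Xxi} with these kernels. For $\se\in\C^3$ the \emph{cell problem} is
\begin{equation}\label{cell}
 u_\se=\bar\cX_\xi v_\se,\qquad v_\se=\se+K\oW_\xi u_\se .
\end{equation}

\begin{Def}
The matrix $\sa(\xi)$ and the \emph{dielectric function} of the material are defined by
$$
 \sa(\xi)\se=\E\,u_\se,\qquad \eps(\rmi\xi)=(1-\sa(\xi))^{-1}.
$$
\end{Def}

These also depend on $c$, which will be shown as a subscript when needed. To control high frequencies we use
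$$
 \bar\rho(\xi)=\E\sum_{x_a\in Q}\Big|\int\bar X_a(0,t)e^{\rmi t\xi}\der t\Big|^2 .
$$

\begin{Prp}\label{bulkprop}
Equations \eqref{bulk} and \eqref{cell} have unique solutions, and
\begin{itemize}
\item[(i)] $\E\bar P=0$, $|\sa(\xi)|\leq\chi$ and $|\sa(\xi)|^2\leq C\bar\rho(\xi)$;
\item[(ii)] $\bar P$, $u_\se$ and $v_\se$ extend to continuous $\cS$-valued functions of $(c,\xi)\in[1,\infty]\times\R$;
\item[(iii)] $\int_{|\xi|>A}\bar\rho(\xi)\,\der\xi\to0$ as $A\to\infty$, uniformly in $c$.
\end{itemize}
\end{Prp}

\begin{proof}
For real $v\in\cS$ let $\mathcal{N}_c(v)=\sum_a\varphi_am(\zeta_a+\varphi_a^*v)$. By \eqref{Lipm} and \eqref{palm}, $\mathcal{N}_c$ has Lipschitz constant at most $\chi$. Apply Prop.~\ref{A2} to each atom, conditionally on the configuration. The bound given there allows dominated convergence, so $c\mapsto\mathcal{N}_c(v)\in\cS$ extends continuously to $[1,\infty]$. Thus $\bar P\mapsto\mathcal{N}_c(K\oW_0\bar P)$ is a contraction that depends continuously on $c\in[1,\infty]$. It has a unique fixed point, which is continuous in $c$. By (S1) and uniqueness, $\bar P$ changes sign with $w$, and hence $\E\bar P=0$.

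By Prop.~\ref{A2} and \eqref{LipX}, the kernels $\bar X_a(0,\cdot)$ are continuous in $c\in[1,\infty]$ for the norm whose square is $\E\sum_{x_a\in Q}\int|\bar X_a(0,t)|^2\der t$. They therefore form a compact family, and (iii) follows from Plancherel's theorem. It also follows, first on bounded fields and then by density, that $\bar\cX_\xi$ is strongly continuous in $(c,\xi)$. Since $\|\bar\cX_\xi\|\leq\chi$, the Neumann series solves \eqref{cell} and gives (ii). It also gives $\|u_\se\|^2\leq C\|\bar\cX_\xi\se\|^2\leq C\bar\rho(\xi)|\se|^2$.

Finally, $K\oW_\xi u_\se$ has mean zero and depends only on $u_\se-\E u_\se$. Therefore
$$
 |\E u_\se|^2+\|u_\se-\E u_\se\|^2=\|u_\se\|^2\leq\chi^2\left(|\se|^2+\|u_\se-\E u_\se\|^2\right),
$$
which shows that $|\sa(\xi)|\leq\chi$.
\end{proof}

\begin{Remark}
In Example \ref{exosc} take $V=\frac12\omega_0^2|z|^2$, a cubic lattice of density $\nu$, and $c=\infty$. Then $\bar X_a$ does not depend on the noise. Parseval's identity and cubic symmetry give $\varphi_a^*\oW_\xi\sum_b\varphi_b=\frac23(1-\nu\|\varrho\|_{L^2}^{-2})$. Solving \eqref{cell} yields the Clausius--Mossotti relation
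$$
 \frac{\eps(\rmi\xi)-1}{\eps(\rmi\xi)+2}=\frac{\nu}{3}\,\frac{e^2}{\omega_0^2+\xi^2}.
$$
For other atoms, $\bar X_a$ is the response of an atom to a small field in the presence of the fluctuating field of the whole medium.
\end{Remark}

\section{The macroscopic limit}

For the $i$-th material we carry out the construction of the last section with the white noise $w^i$ of \eqref{noise}, and we mark the resulting objects by an index $i$. They are then defined on the same probability space as the finite system, with the same $\zeta_a$, $K$ and $\eta$. Let $\sa(\xi)$ now denote the function equal to $\sa_i(\xi)$ on $\Omega_i$ and to zero outside $\Omega$. We put $\eps(\rmi\xi)=(1-\sa(\xi))^{-1}$ and $\kappa=R\xi/c$.

\subsection{Convergence of the two-point function}
In this subsection all limits are taken as $R\to\infty$. They are uniform in $s\in[0,1]$, in $c\geq1$, for $\xi$ in bounded sets, and for the functions $g,g'$ and the fields $u$ in compact sets. For a scalar function $g$ and $u\in\cS_i$ we have $\|g_Ru\|_\cK=\|g\|\,\|u\|$. The expressions in the next proposition are therefore uniformly bounded and linear in each argument, and it suffices to check them for fixed arguments in dense sets.

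\begin{Prp}\label{twoscale}
Let $g\in L^2(\Omega_i)$ be scalar and let $u\in\cS_i$.
\begin{itemize}
\item[(i)] $\bW^s_\xi(g_Ru)=g_R\,\oW_\xi u+\left(W^s(\kappa)\,g\,\E u\right)_R+o(1)$ in $\cK$.
\item[(ii)] $|X_a(0,t)-\bar X_a(0,t)|\leq d_a\,e^{-\gamma'|t|}$, where $\E\sum_{a\in\Lambda}d_a^2=o(R^3)$.
\item[(iii)] $\cX_\xi(g_Ru)=g_R\,\bar\cX_\xi u+o(1)$ in $\cK$. If $g'\in L^2$ vanishes on $\Omega$, then $\cX_\xi g'_R=o(1)$.
\end{itemize}
\end{Prp}

\begin{proof}
For constant $u$, statement (i) holds without error by scaling. So let $\E u=0$. The spectral measure $\sigma$ of $u$ with respect to $\sk$ then gives no mass to the origin. Conjugation by $e^{\rmi x\cdot\sk}$ turns $g_Ru$ into $g_R\otimes u$ and $-\rmi\nabla$ into $-\rmi\nabla+\sk$. The gradient of the symbol \eqref{symbol} in $k$ is at most $C/|k|$, uniformly in the second variable. Hence
$$
 \|\bW_\xi(g_Ru)-g_R\oW_\xi u\|^2\leq C\iint\min\Big(1,\frac{|p|}{R|k|}\Big)^2|\hat g(p)|^2\,\der p\,\der\sigma(k)\to0 .
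$$
Multiplying by $1_{RO_i}+s\sum_{j\neq i}1_{RO_j}$ gives (i).

For (ii) let $\bar\psi=(\bar\psi_a)_{a\in\Lambda}$. The field $\iota\,m(\bar\psi)$ differs from $\sum_i1_{R\Omega_i}\bar P^i$ only in boundary layers of volume $o(R^3)$, where both are bounded by $|\bar P^i|$. By Prop.~\ref{bulkprop}, the fields $\bar P^i$ have mean zero and stay in a compact set. Applying (i) with $g=1_{\Omega_i}$ gives
$$
 \bW^s_0\,\iota\,m(\bar\psi)=\sum_i1_{R\Omega_i}\oW_0\bar P^i+o(R^{3/2}).
$$
We apply $K\iota^*$ and discard the boundary layers once more. By \eqref{bulk} we obtain
$$
 \bar\psi=\zeta+K\Gamma\,m(\bar\psi)+o(R^{3/2})
$$
in the norm $(\E\sum_a|\psi_a(0)|^2)^{1/2}$ on time-stationary families. In this norm the right side of \eqref{fix} has Lipschitz constant at most $\chi$. Therefore $\E\sum_a|\psi_a(0)-\bar\psi_a(0)|^2=o(R^3)$, and (ii) follows from \eqref{LipX} and stationarity.

For (iii) we may assume that $u$ is bounded and that $g$ is continuous with compact support in $\Omega_i$. For large $R$, all atoms of the $i$-th material that meet the support of $g_R$ belong to $\Lambda_i$. Since $|\varphi_a^*g_Ru|\leq CR^{-3/2}$, replacing $X_a$ by $\bar X_a$ causes an error of squared norm at most $CR^{-3}\E\sum_ad_a^2=o(1)$. The oscillation of $g_R$ on the support of each $\varphi_a$ is $o(R^{-3/2})$, so $g_R$ can then be pulled out. For the last claim we may take $g'$ with compact support in $\R^3\setminus\overline\Omega$, and then $\cX_\xi g'_R=0$ for large $R$.
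\end{proof}

\begin{Thm}\label{hom}
For $g,g'\in L^2$ we have
$$
 \E\left|\la S^s_R(\xi)g,g'\ra-\la M^s(\sa(\xi),R\xi/c)\,g,g'\ra\right|\to0 .
$$
\end{Thm}

\begin{proof}
Let $d\in L^2$ solve the macroscopic equation $d=g+W^s(\kappa)\sa d$, so that $\sa d=M^sg$. Since $W$ is strongly continuous on $[-\infty,\infty]$ and $\|\sa\|\leq\chi$, the function $d$ stays in a compact set. By Prop.~\ref{bulkprop}, so do the solutions $u^i_l,v^i_l$ of \eqref{cell} for the standard basis vectors $\se_l$. Define
$$
 \tilde u=\sum_{i=1}^N\sum_{l=1}^3(1_{\Omega_i}d_l)_R\,u^i_l .
$$
By Prop.~\ref{twoscale}(i),
\begin{align*}
 g_R+K\bW^s_\xi\tilde u&=\left(g+W^s(\kappa)\sa d\right)_R+\sum_{i,l}(1_{\Omega_i}d_l)_R\,K\oW_\xi u^i_l+o(1)\\
 &=(1_{\R^3\setminus\Omega}\,d)_R+\sum_{i,l}(1_{\Omega_i}d_l)_R\,v^i_l+o(1).
\end{align*}
Prop.~\ref{twoscale}(iii) and \eqref{cell} now give $\cX_\xi(g_R+K\bW^s_\xi\tilde u)=\tilde u+o(1)$. Since $\|\cX_\xi K\bW_\xi^s\|\leq\chi<1$, this implies
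$$
 (1-\cX_\xi K\bW^s_\xi)^{-1}\cX_\xi\,g_R=\tilde u+o(1).
$$
By the mean ergodic theorem, $\la\tilde u,g'_R\ra-\la\sa d,g'\ra\to0$ in $L^2(\PP)$. The claim follows from \eqref{SR}.
\end{proof}

As a first consequence, the dielectric function can be described without the auxiliary noise.

\begin{Thm}\label{kubo}
Consider a single body $R\Omega$, and let $\sigma_R(\xi)$ be the spectral density of the Euclidean two-point function of its total dipole moment $\int P\,\der x$. For fixed $c<\infty$ and $\xi\neq0$,
$$
 1-\eps(\rmi\xi)^{-1}=\lim_{R\to\infty}\frac{\E\,\sigma_R(\xi)}{|R\Omega|}.
$$
For all $(c,\xi)\in[1,\infty]\times\R$ the matrix $\eps_c(\rmi\xi)$ is real symmetric, even in $\xi$, and satisfies $1\leq\eps_c\leq(1-\chi)^{-1}$.
\end{Thm}

\begin{proof}
Apply Theorem \ref{hom} with $N=1$, and with $g,g'$ constant on $O_1$. We have $|\kappa|\to\infty$, so $W(\kappa)\to0$ and $M^s\to\sa$ strongly. This proves the formula. The remaining properties follow from those of $S^s_R(\xi)$ and from Prop.~\ref{bulkprop}(i) and (ii).
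\end{proof}

\subsection{The photon field}
The relevant time scale is $T_R=\max(1,R/c)$. For $f\in C^\infty_0(\R^4;\R^3)$ let
$$
 f^R(x,t)=R^{-\frac32}T_R^{-\frac12}f(x/R,t/T_R),\qquad \hat f(\xi)=\int f(\cdot,t)e^{-\rmi t\xi}\der t .
$$

\begin{Thm}\label{field}
As $R\to\infty$ we have, uniformly in $c\geq1$,
$$
 \E\left|\log\mathcal{Z}(f^R)-\frac1{4\pi}\int_\R\big\la\eps\Delta_\eps(\Delta_\eps+\kappa^2)^{-1}\hat f(\xi),\hat f(\xi)\big\ra\der\xi\right|\to0,
$$
where in the integrand $\eps=\eps(\rmi\xi/T_R)$ and $\kappa=R\xi/(cT_R)$.
\end{Thm}

\begin{proof}
The functions $\bW f^R$ are bounded in $L^2$ and tend to zero in $L^4$, uniformly in $c$. By \eqref{genf} and Prop.~\ref{gauss},
$$
 \log\mathcal{Z}(f^R)=\frac1{4\pi}\int_\R\big\la\left(W(\kappa)+W(\kappa)S^1_R(\xi/T_R)W(\kappa)\right)\hat f(\xi),\hat f(\xi)\big\ra\der\xi+o(1).
$$
The operators in the integrand are uniformly bounded. For bounded $\xi$ the functions $W(\kappa)\hat f(\xi)$ stay in a compact set. By Theorem \ref{hom} we may therefore replace $S^1_R$ by $M^1$, and Prop.~\ref{macro}(iv) finishes the proof.
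\end{proof}

For fixed $c$ and large $R$ we have $\kappa=\xi$, and $\eps$ tends to its static value. The limit is then the Gaussian field with two-point function $\frac12\eps\Delta_\eps^{1/2}\exp(-|t|\Delta_\eps^{1/2})$. At $t=0$ this is the expression found in \cite{S}, for smooth scalar $\eps$, for the electric part of the reduced two-point function.

\subsection{The Lifshitz formula}
The Lifshitz energy of the bodies $R\Omega_i$ is
$$
 \ELif=\frac1{2\pi}\int_0^\infty\Xi\left(\eps(\rmi\xi),R\xi/c\right)\der\xi .
$$
To describe forces, fix a unit vector $\se$. For small $r$ let $\Eint(r)$ and $\ELif(r)$ be the energies after the first body, with all its atoms, has been translated by $rR\se$.

\begin{Thm}\label{main}
Let the bodies be made of stationary ergodic materials of stable atoms. Then
$$
 \lim_{R\to\infty}\;\sup_{c\geq1}\;\max(1,R/c)\;\E\,|\Eint-\ELif|=0 .
$$
Both energies are continuously differentiable in $r$ near zero, and the same statement holds for their derivatives at $r=0$.
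\end{Thm}

\begin{proof}
By Prop.~\ref{energy} and Prop.~\ref{macro}(i) and (ii),
\begin{equation}\label{diff}
 \E|\Eint-\ELif|\leq\int_0^1\int_\R e^{-\delta R|\xi|/c}\,b_R(s,\xi)\,\der\xi\,\der s,
\end{equation}
where
$$
 b_R(s,\x)=\sum_{p,p'}\ell_{pp'}\,\E\left|\la(S^s_R(\xi)-M^s)g_{p'},g_p\ra\right|
$$
and the sum runs over pairs belonging to different bodies. Fix $A\geq1$. By Theorem \ref{hom} and the summability of $\ell_{pp'}$, we have $b_R\to0$ uniformly in $s$, $c$ and $|\xi|\leq A$. The contribution of these frequencies to \eqref{diff} is therefore $o(\min(1,c/R))$.

For high frequencies we use that $\cX_\xi$ and $\sa$ do not connect different bodies. The first terms of the two Neumann series thus drop out. Writing $g=g_{p'}$ and $g'=g_p$, we have
$$
 \la S^s_R(\xi)g,g'\ra=\E_w\la K\bW^s_\xi(1-\cX_\xi K\bW^s_\xi)^{-1}\cX_\xi g_R,\;\cX_\xi g'_R\ra .
$$
The functions $g_R,g'_R$ are deterministic and bounded by $R^{-3/2}$. So the mean absolute value of this expression is at most $C\rho_R(\xi)$, where
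$$
 \rho_R(\xi)=R^{-3}\,\E\sum_{a\in\Lambda}\Big|\int X_a(0,t)e^{\rmi t\xi}\der t\Big|^2 .
$$
In the same way $|\la M^sg,g'\ra|\leq C\|\sa(\xi)\|^2\leq C\sum_i\bar\rho_i(\xi)$. By Prop.~\ref{twoscale}(ii) and Plancherel's theorem, $\rho_R\leq C\sum_i\bar\rho_i+\rho'_R$, with $\int\rho'_R\,\der\xi\to0$ uniformly in $s$ and $c$. For $|\xi|>A$ we also have $e^{-\delta R|\xi|/c}\leq C\min(1,c/R)$. Altogether
$$
 \limsup_{R\to\infty}\;\sup_{c\geq1}\;\max(1,R/c)\,\E|\Eint-\ELif|\leq C\sup_{c\geq 1}\sum_i\int_{|\xi|>A}\bar\rho_i(\xi)\,\der\xi .
$$
By Prop.~\ref{bulkprop}(iii) the right side tends to zero as $A\to\infty$.

We turn to the derivatives. In coordinates that move with the first body, only the off-diagonal blocks of $W$ depend on $r$. Let $\dot W'$ be their derivative. Its kernel consists of first derivatives of the kernel of $W$ between different bodies, so it has an expansion as in Prop.~\ref{macro}(i). Differentiating the determinant, and repeating the proof of Prop.~\ref{energy} with $r$ in place of $s$, gives
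$$
 \partial_r\ELif=-\frac1{4\pi}\int_\R\tr(\dot W'M^1)\,\der\xi,\qquad
 \partial_r\Eint=-\frac1{4\pi}\int_\R\tr(\dot W'S^1_R)\,\der\xi .
$$
The second identity is first obtained in integrated form. Its right side is continuous in $r$, because $\iota$, $\zeta$ and $\Gamma$, and hence the fixed point of \eqref{fix}, depend continuously on $r$. The difference of the two derivatives satisfies \eqref{diff}, with different constants $\ell_{pp'}$, and the argument above applies.
\end{proof}

\subsubsection{The classical regimes}
The proof has shown that $|\Xi(\eps(\rmi\xi),\kappa)|\leq Ce^{-\delta|\kappa|}\sum_i\bar\rho_i(\xi)$. Together with the continuity of $\eps_c(\rmi\xi)$ on $[1,\infty]\times\R$, this identifies the following limits in $L^1(\PP)$. For fixed $c$ one obtains the retarded Casimir law
$$
 \frac Rc\,\Eint\to\frac1{2\pi}\int_0^\infty\Xi(\eps_c(0),\kappa)\,\der\kappa .
$$
If $R\to\infty$ and $R/c\to T\in[0,\infty)$, then
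$$
 \Eint\to\frac1{2\pi}\int_0^\infty\Xi(\eps_\infty(\rmi\xi),T\xi)\,\der\xi .
$$
For $T>0$ this is the Lifshitz formula with both dispersion and retardation. For $T=0$ it is the non-retarded van der Waals energy.

\subsubsection{The size of the main term}
Suppose $N\geq2$ and that the materials consist of atoms as in Example \ref{exosc}, with $e\neq0$ and density $\nu>0$. Combining \eqref{CR} with Prop.~\ref{rep} and Theorem \ref{kubo} gives $\sa_i(\xi)\geq\nu e^2/(\xi^2+\omega_1^2)$. By Prop.~\ref{macro}(iii) and compactness, $\Xi$ is negative and bounded away from zero for $|\xi|,|\kappa|\leq1$. Hence $\ELif\leq-C^{-1}\min(1,c/R)$, and Theorem \ref{main} says that $\Eint/\ELif\to1$ in $L^1(\PP)$, uniformly in $c$.

\appendix

\section{Some estimates for a single atom}

In the first two propositions the atom is stable. Besides functions, we allow $\psi$ to contain finitely many point masses.

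\begin{Prp}\label{A1}
With respect to $\mu_\psi$, the centred moments of $q(t)$ are bounded uniformly in $\psi$ and $t$, and the third cumulant at times $t,t',t''$ is bounded by $Ce^{-\gamma'(|t-t'|+|t-t''|)}$. The maps $m$ and $X$ extend to all $\psi$ with $\int e^{-\gamma'|t|}|\psi|<\infty$, and they satisfy \eqref{Lipm} and \eqref{LipX}.
\end{Prp}

\begin{proof}
The process $q$ is continuous in mean square and has exponential moments. Condition (S3) therefore extends to point masses by approximation. For a unit vector $\se$, the second derivative of $\theta\mapsto U(\psi+\theta\se\delta_t)$ is at most $j_0$. So $q(t)-m(\psi)(t)$ is uniformly subgaussian, which bounds its moments.

Let $F(\theta)=X_{\psi+\theta\se\delta_{t''}}(t,t')$. Then $|F|\leq j(t-t')$, and $|F''|\leq C$ because $F''$ is a fourth cumulant. Hence the third cumulant $F'(0)$ is at most $Cj(t-t')^{1/2}$. By symmetry it is also at most $Cj(t-t'')^{1/2}$, and we take the geometric mean. Integration along the segment from $\psi$ to $\psi'$ gives \eqref{Lipm} and \eqref{LipX} for compactly supported fields. These estimates define the extension by continuity.
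\end{proof}

Let $\zeta_c=\varphi^*\bW^{1/2}w$, where $w$ is a white noise on $\R^4$. The covariance $\Gamma_c(t)=\frac12\varphi^*\omega e^{-\omega|t|}\Pi\varphi$ has norm at most one as an operator, and $\int|\Gamma_c(t)|\der t\leq n$. As $c\to\infty$ the process $\zeta_c$ becomes white in time, so that \eqref{Lipm} does not control this limit.

\begin{Prp}\label{A2}
Let $v$ be a random field with $\sup_t\E|v(t)|^2<\infty$, which may depend on $w$. Then $m(\zeta_c+v)(0)$ and $X_{\zeta_c+v}(0,t)$ extend to continuous functions of $c\in[1,\infty]$ with values in $L^2(\PP)$. Moreover,
$$
 \E|m(\zeta_c+v)(0)|^2\leq C\Big(1+\sup_t\E|v(t)|^2\Big).
$$
\end{Prp}

\begin{proof}
The map $\psi\mapsto m(\psi)(0)$ is odd, and it is Lipschitz for the $L^2$-norm. By Gaussian concentration, all moments of $m(\zeta_c)(0)$ are bounded uniformly in $c$. With \eqref{Lipm} this gives the stated bound and the uniform integrability of $|m(\zeta_c+v)(0)|^2$. It is therefore enough to prove the Cauchy property in probability as $c,c'\to c_*\in[1,\infty]$.

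By \eqref{Lipm} and \eqref{LipX} we may assume that $v$ takes finitely many values, all compactly supported, and then that $v$ is deterministic. By Prop.~\ref{A1}, $X_\psi(0,t)\se$ differs from $\theta^{-1}(m(\psi+\theta\se\delta_t)-m(\psi))(0)$ by at most $C|\theta|$. If we allow a point mass in $v$, it thus suffices to treat $m$.

We first localise in time. Let $I=[-A,A]$ contain the support of $v$, and let $I'\supset I$ be a bounded interval. Then
$$
 m(1_{I'}\zeta_c+v)(0)-m(1_I\zeta_c+v)(0)=\int_0^1\!\int F_\theta(t)\zeta_c(t)\,\der t\,\der\theta,
$$
where $F_\theta(t)=1_{I'\setminus I}(t)X_{\psi_\theta}(0,t)$ and $\psi_\theta=(1_I+\theta1_{I'\setminus I})\zeta_c+v$. Let $F'_\theta(t,t')$ be the functional derivative of $F_\theta(t)$ with respect to $\zeta_c(t')$. By Prop.~\ref{A1} it is bounded by $C1_{|t|>A}e^{-\gamma'(|t|+|t'|)}$. Gaussian integration by parts writes $\int F_\theta\zeta_c\,\der t$ as the contraction of $F'_\theta$ with $\Gamma_c$ plus a divergence. Since $\Gamma_c\leq1$, the divergence has second moment at most $\E\|F_\theta\|^2_{L^2}+\E\|F'_\theta\|^2_{L^2}$, see \cite[Section 1.3]{N}. Both terms are therefore $O(e^{-\gamma'A})$ in $L^2(\PP)$, uniformly in $c$ and $I'$. Letting $I'\uparrow\R$, we see that $\zeta_c$ may be replaced by $1_I\zeta_c$ with $I$ fixed.

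Now let $\psi=1_I\zeta_c+v$ and $\psi'=1_I\zeta_{c'}+v$. The function $U$ is convex and non-negative. So for every $\psi''$ on the segment between $\psi$ and $\psi'$, the third moment of the density $\der\mu_{\psi''}/\der\mu$ is at most $e^{U(3\psi)+U(3\psi')}$. Differentiating along the segment, and using H\"older's inequality and Prop.~\ref{A1}, gives
$$
 |m(\psi)(0)-m(\psi')(0)|\leq C\,e^{U(3\psi)+U(3\psi')}\left(\int\la q,\psi-\psi'\ra^2\der\mu\right)^{\frac12}.
$$
Gaussian integration by parts and (S3) show that $|\partial_\theta\E\,U(3\theta1_I\zeta_c+3v)|\leq C|I|$ for $0\leq\theta\leq1$. Hence $\E\,U(3\psi)$ is bounded uniformly in $c$, and the exponential factor is bounded in probability. The operators $\bW^{1/2}$ are strongly continuous in $c\in[1,\infty]$. Thus $\E\la q,\psi-\psi'\ra^2\to0$ for almost every path $q$, with majorant $4\int_I|q|^2$. The last factor therefore tends to zero in $L^2(\PP)$.
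\end{proof}

It remains to verify stability in the examples. The proof uses the preservation of log-concavity \cite{BL} and a reflection coupling with a concave distance, as in \cite{E}. Related estimates for Feynman--Kac semigroups appear in \cite{Co}.

\begin{Prp}\label{A3}
The following hold.
\begin{itemize}
\item[(i)] If $h=\frac{\omega_0}{2}(1-\sigma_x)$ and $q=\lambda\sigma_z$, then $|X_\psi(t,t')|\leq\lambda^2e^{-\omega_0|t-t'|}$.
\item[(ii)] Let $h=-\frac12\nabla^2+V_0+V_1-\mathrm{const}$ on $\R^n$ and $q=\lambda z$. Assume that $V_0,V_1$ are smooth with bounded second derivatives, that $\nabla^2V_0\geq\omega_0^2>0$, and that $|\nabla V_1|\leq M$. Then
$$
 |X_\psi(t,t')|\leq\lambda^2C_0\,e^{-\gamma|t-t'|},
$$
where $C_0$ and $\gamma>0$ depend only on $\omega_0,M,n$. If $V_1=0$ one can take $C_0=1/(2\omega_0)$ and $\gamma=\omega_0$. If $\nabla^2(V_0+V_1)\leq\omega_1^2$, then as operators
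\begin{equation}\label{CR}
 X_\psi\geq\lambda^2(-\partial_t^2+\omega_1^2)^{-1}.
\end{equation}
\end{itemize}
Conditions (S1) and (S2) hold in case (i). They hold in case (ii) if $V_0+V_1$ is even and $\lambda^2<\omega_0^2$. Accordingly, the potential $V$ in Example \ref{exosc} is always taken to be even.
\end{Prp}

\begin{proof}
The last assertions are immediate. By continuity we may assume that $\psi$ is smooth. With respect to $\mu_\psi$ the process is an inhomogeneous Markov process. It is the Doob transform by the positive solution $F_t$ of the backward Feynman--Kac equation that equals the ground state for large $t$. Let $t<t'$.

In case (i) the two jump rates are $\frac{\omega_0}{2}(F_t(1)/F_t(-1))^{\pm1}$, and their sum is at least $\omega_0$. The conditional expectation of $q(t')$ given $q(t)$ is therefore affine, with slope between $0$ and $e^{-\omega_0(t'-t)}$. This proves (i).

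In case (ii) the process solves $\der z=b_t(z)\der t+\der B_t$ with $b_t=\nabla\log F_t$. Up to normalisation, $F_t$ is the pointwise limit as $T\to\infty$ of the solutions $F^T_t$ with terminal value $e^{-\omega_0|z|^2/2}$ at time $T$. If $V_1=0$, then $e^{\omega_0|z|^2/2}F^T_t$ is the expectation of a log-concave functional of an Ornstein--Uhlenbeck process. By Pr\'ekopa's theorem it is log-concave. Two solutions of the corresponding diffusion with the same noise thus approach each other at rate $\omega_0$. Adding $V_1$ multiplies $F^T_t$ by the expectation of $\exp(-\int_t^TV_1)$ along that diffusion. By the same coupling, the logarithm of this factor has Lipschitz constant at most $M/\omega_0$. Letting $T\to\infty$, we find that $\log F_t+\frac12\omega_0|z|^2$ is the sum of a concave function and a function with this Lipschitz constant. With $\beta=2M/\omega_0$ we conclude that
\begin{equation}\label{drift}
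 (b_t(z)-b_t(z'))\cdot(z-z')\leq-\omega_0|z-z'|^2+\beta|z-z'| .
\end{equation}

Let $\Phi(z)$ be the conditional expectation of $z(t')$ given $z(t)=z$. If $V_1=0$, then $\Phi$ has Lipschitz constant at most $e^{-\omega_0(t'-t)}$. The density of $z(t)$ is the product of $F_t$ and the corresponding forward solution, so its logarithm has Hessian at most $-2\omega_0$. By the Brascamp--Lieb inequality, a $1$-Lipschitz function of $z(t)$ has variance at most $1/(2\omega_0)$. The Cauchy--Schwarz inequality gives the stated constants.

In general take $M>0$ and couple two solutions by reflection. Until they meet, their distance $r$ satisfies $\der r\leq(\beta-\omega_0r)\der t+2\,\der B_t$. Let
$$
 \phi(r)=r+\alpha\beta^{-1}(1-e^{-\beta r}),\qquad \alpha=e^{2\beta^2/\omega_0}.
$$
Then $r\leq\phi\leq(1+\alpha)r$. Considering $r\leq2\beta/\omega_0$ and $r\geq2\beta/\omega_0$ separately, we get
$$
 2\phi''+(\beta-\omega_0r)\phi'\leq\beta-\alpha\beta e^{-\beta r}-\omega_0r\leq-\tfrac12\omega_0r .
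$$
Hence $\Phi$ has Lipschitz constant at most $(1+\alpha)e^{-\gamma(t'-t)}$, with $\gamma=\omega_0/(2+2\alpha)$. For two independent copies of the process, \eqref{drift} shows that the mean square distance $y(t)$ satisfies $\dot y\leq-2\omega_0y+2\beta\sqrt y+2n$. It is bounded in $t$, because $\der\mu_\psi/\der\mu$ is square integrable. It is therefore bounded by a constant depending only on $\omega_0,M,n$. Writing the covariance of $z(t)$ and $\Phi(z(t))$ in terms of the two copies gives the upper bound.

Finally, for $g\in C^\infty_0(\R;\R^n)$, the family of translates of the path measure by $\theta g$ has Fisher information equal to the mean of $\int(|\dot g|^2+g\cdot\nabla^2(V_0+V_1)g)\der t$. By the Cram\'er--Rao inequality,
$$
 \lambda^2\la f,g\ra^2\leq\la X_\psi f,f\ra\int\left(|\dot g|^2+\omega_1^2|g|^2\right)\der t .
$$
Optimising over $g$ gives \eqref{CR}.
\end{proof}

\begin{thebibliography}{99}

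\bibitem{AS} I.~Anapolitanos and I.~M.~Sigal, \emph{Long-range behavior of the van der Waals force}, Comm. Pure Appl. Math. \textbf{70} (2017), 1633--1671.

\bibitem{BB} R.~Bauerschmidt and T.~Bodineau, \emph{A very simple proof of the LSI for high temperature spin systems}, J. Funct. Anal. \textbf{276} (2019), 2582--2588.

\bibitem{BL} H.~J.~Brascamp and E.~H.~Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. \textbf{22} (1976), 366--389.

\bibitem{BM} P.~R.~Buenzli and Ph.~A.~Martin, \emph{Microscopic theory of the Casimir force at thermal equilibrium: large-separation asymptotics}, Phys. Rev. E \textbf{77} (2008), 011114.

\bibitem{Co} G.~Conforti, \emph{Weak semiconvexity estimates for Schr\"odinger potentials and logarithmic Sobolev inequality for Schr\"odinger bridges}, Probab. Theory Related Fields \textbf{189} (2024).

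\bibitem{CS} J.~G.~Conlon and T.~Spencer, \emph{A strong central limit theorem for a class of random surfaces}, Comm. Math. Phys. \textbf{325} (2014), 1--15.

\bibitem{E} A.~Eberle, \emph{Reflection couplings and contraction rates for diffusions}, Probab. Theory Related Fields \textbf{166} (2016), 851--886.

\bibitem{EGJK} T.~Emig, N.~Graham, R.~L.~Jaffe and M.~Kardar, \emph{Casimir forces between arbitrary compact objects}, Phys. Rev. Lett. \textbf{99} (2007), 170403.

\bibitem{FS} Y.-L.~Fang and A.~Strohmaier, \emph{A mathematical analysis of Casimir interactions I: the scalar field}, Ann. Henri Poincar\'e \textbf{23} (2022), 1399--1449.

\bibitem{FuS} T.~Funaki and H.~Spohn, \emph{Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model}, Comm. Math. Phys. \textbf{185} (1997), 1--36.

\bibitem{GOS} G.~Giacomin, S.~Olla and H.~Spohn, \emph{Equilibrium fluctuations for $\nabla\varphi$ interface model}, Ann. Probab. \textbf{29} (2001), 1138--1172.

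\bibitem{GP} K.~Golden and G.~Papanicolaou, \emph{Bounds for effective parameters of heterogeneous media by analytic continuation}, Comm. Math. Phys. \textbf{90} (1983), 473--491.

\bibitem{HSV} M.~Hairer, A.~M.~Stuart and J.~Voss, \emph{Analysis of SPDEs arising in path sampling II: the nonlinear case}, Ann. Appl. Probab. \textbf{17} (2007), 1657--1706.

\bibitem{HSW} F.~Hanisch, A.~Strohmaier and A.~Waters, \emph{A relative trace formula for obstacle scattering}, Duke Math. J. \textbf{171} (2022), 2233--2274.

\bibitem{HS} B.~Helffer and J.~Sj\"ostrand, \emph{On the correlation for Kac-like models in the convex case}, J. Stat. Phys. \textbf{74} (1994), 349--409.

\bibitem{HoS} A.~Hofmann and A.~Strohmaier, \emph{Relative trace formulas for obstacle scattering with Neumann and transmission boundary conditions}, arXiv:2605.21201.

\bibitem{HoB} J.~S.~H{\o}ye and I.~Brevik, \emph{Van der Waals force derived from a quantum statistical mechanical path integral method}, Physica A \textbf{259} (1998), 165--182.

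\bibitem{HB} B.~Huttner and S.~M.~Barnett, \emph{Quantization of the electromagnetic field in dielectrics}, Phys. Rev. A \textbf{46} (1992), 4306--4322.

\bibitem{KK} O.~Kenneth and I.~Klich, \emph{Casimir forces in a T-operator approach}, Phys. Rev. B \textbf{78} (2008), 014103.

\bibitem{LT} E.~H.~Lieb and W.~Thirring, \emph{Universal nature of van der Waals forces for Coulomb systems}, Phys. Rev. A \textbf{34} (1986), 40--46.

\bibitem{L} E.~M.~Lifshitz, \emph{The theory of molecular attractive forces between solids}, Sov. Phys. JETP \textbf{2} (1956), 73--83.

\bibitem{LHB} J.~L\H{o}rinczi, F.~Hiroshima and V.~Betz, \emph{Feynman--Kac-type theorems and Gibbs measures on path space}, de Gruyter, Berlin, 2011.

\bibitem{M} T.~Miyao, \emph{Note on the retarded van der Waals potential within the dipole approximation}, SIGMA \textbf{16} (2020), 036.

\bibitem{MS1} T.~Miyao and H.~Spohn, \emph{The retarded van der Waals potential: revisited}, J. Math. Phys. \textbf{50} (2009), 072103.

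\bibitem{MS2} T.~Miyao and H.~Spohn, \emph{Scale dependence of the retarded van der Waals potential}, J. Math. Phys. \textbf{53} (2012), 095215.

\bibitem{NS} A.~Naddaf and T.~Spencer, \emph{On homogenization and scaling limit of some gradient perturbations of a massless free field}, Comm. Math. Phys. \textbf{183} (1997), 55--84.

\bibitem{N} D.~Nualart, \emph{The Malliavin calculus and related topics}, 2nd ed., Springer, Berlin, 2006.

\bibitem{O} M.~Olivieri, \emph{The Casimir--Polder effect for an approximate Pauli--Fierz model: the atom plus wall case}, arXiv:2208.02203.

\bibitem{PZ} E.~A.~Power and S.~Zienau, \emph{Coulomb gauge in non-relativistic quantum electro-dynamics and the shape of spectral lines}, Philos. Trans. Roy. Soc. London A \textbf{251} (1959), 427--454.

\bibitem{R} M.~J.~Renne, \emph{Microscopic theory of retarded van der Waals forces between macroscopic dielectric bodies}, Physica \textbf{56} (1971), 125--137.

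\bibitem{S} A.~Strohmaier, \emph{The classical and quantum photon field for non-compact manifolds with boundary and in possibly inhomogeneous media}, Comm. Math. Phys. \textbf{387} (2021), 1441--1489.

\bibitem{SW} A.~Strohmaier and A.~Waters, \emph{The relative trace formula in electromagnetic scattering and boundary layer operators}, Anal. PDE \textbf{18} (2025).

\end{thebibliography}

\end{document}
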